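\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=25mm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Cc}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}

\begin{document}
\title{Motion of Rough Curves in Minkowski Space $R_1^3$, Supercritical Well-posedness of the SO(2,1) Spin Equation and Formation of Null Segments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the motion of curves in $R_1^3$ that corresponds to the SO(2,1) Heisenberg spin equation and to the defocusing nonlinear Schr\"odinger equation (NLSE). We prove that it extends uniquely to a continuous global flow on all causal curves of finite chord-arc excess. No smallness is assumed, and the tangent need not be continuous. In particular, all spin fields that differ from a constant by an $L^2$ function are admitted, which is half a derivative below the scaling threshold. Next we show that a curve which is straight and timelike outside a bounded set becomes smooth at once. Reversing time, we obtain a smooth timelike curve that develops a null segment, while its whole magnetization concentrates at one point.
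\end{abstract}

\section{Introduction}

A moving curve often gives the most transparent picture of a soliton equation. The vortex filament of Hasimoto [1] and the continuum Heisenberg ferromagnet [2,3] are the classical examples, and both lead to the focusing NLSE. The defocusing NLSE corresponds to spins in the hyperbolic plane and to timelike curves in $R_1^3$, see Ding [4] and Ding and Inoguchi [5]. Muniraja and Lakshmanan [6] derived this correspondence, together with the AKNS eigenvalue problem, from the Serret-Frenet equations. All these derivations concern smooth curves.

How rough the curve may be is a harder question. The usual approach is to solve the NLSE and rebuild the moving frame [7]. Harrop-Griffiths, Killip and Visan [8] proved that the NLSE flow extends continuously to $H^s(\R)$ for $s>-1/2$, and the equation is ill-posed below this value. The NLSE field has the regularity of the derivative of the spin, so this approach needs a spin field with more than half a derivative. The survey [9] explains that the general theory misses even the scaling-critical spaces. The recent flows of Kotani, Wang, Xu and Zhang [10] dispense with decay at infinity, but require several derivatives.

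At the critical regularity special families are understood. Banica and Vega [11] constructed the motion of Euclidean polygonal lines whose corners lie at integer values of the arc length, with uniqueness within an ansatz. In $R_1^3$ the self-similar solutions with one corner were studied in [12], and regular polygons in [13].

Our aim is to carry the correspondence of [6] beyond these thresholds. We construct a unique continuous global flow on the causal curves of finite chord-arc excess (Theorem 1). On curves of finite magnetization it is continuous in the $L^2$ norm of the slope (Theorem 2). A curve that is straight and timelike outside a bounded set, for example any timelike polygonal line with finitely many corners, evolves as a smooth classical solution for $t\neq0$ (Theorem 3). It follows that timelike curves can develop null segments, so such segments must be allowed from the outset.

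We rely on two earlier lines of work. Bessonov and Denisov [14] described the canonical systems whose spectral measures satisfy the Szeg\H o condition, and in [15] they used the resulting entropy to bound Sobolev norms of $L^2$ solutions of the NLSE. Their theorem identifies our class of curves. Remling [16] proposed to regard integrable flows as the action of entire matrix functions on Weyl functions, and proved a rigidity theorem for polynomial matrices [17]. Obstacles to defining flows on general canonical systems are discussed in [16,18]. We use these entire matrices instead of scattering data, which need not determine the potential in the Szeg\H o class, as is known for discrete problems [19,20]. The new steps are an a priori bound for the matrix of time evolution and a rigidity theorem for matrices of zero exponential type.

The next two sections fix the notation and recall the smooth theory. Section 4 sets up the eigenvalue problem on a rough curve, and Sections 5 to 8 establish the results.

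\section{Causal Curves in the Minkowski Space $R_1^3$}

As in [6], the scalar and vector products are
\[
v\cdot w=-v_1w_1+v_2w_2+v_3w_3,\qquad
v\wedge w=(v_3w_2-v_2w_3,\ v_3w_1-v_1w_3,\ v_1w_2-v_2w_1).
\]
We identify $R_1^3$ with $su(1,1)$ by
\begin{equation}
\hat v=i\begin{pmatrix}-v_1&v_2+iv_3\\-v_2+iv_3&v_1\end{pmatrix},
\qquad \hat v\hat w=(v\cdot w)I-\widehat{v\wedge w}.
\end{equation}
We put $e=(1,0,0)$, so that $\hat e=\mathrm{diag}(-i,i)$.

By a \emph{causal curve} $\Gamma$ we mean a graph $X(r)=(r,\gamma(r))$, $r\in\R$, with $\gamma:\R\to\R^2$ Lipschitz, together with a choice of arc length function $\xi$:
\begin{equation}
p=\gamma',\qquad |p|\le1,\qquad \xi(r)=\xi(0)+\int_0^r\sqrt{1-|p|^2}.
\end{equation}
The curve is timelike if $|p|<1$ almost everywhere. In that case $x=\xi(r)$ can be used as parameter, and the spin $S=X_x$ satisfies $S\cdot S=-1$, $S_1\ge1$. On a null arc $\xi$ is constant.

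Suppose that $\xi$ maps $\R$ onto $\R$, and fix a point $X^{(0)}$ of $\Gamma$. For $j\in\mathbb Z$ let $X^{(j)}$ be the first point, starting from $X^{(0)}$, at signed arc length $j$ from it. In $R_1^3$ a chord is at least as long as its causal arc. Hence the \emph{chord-arc excess}
\begin{equation}\label{excess}
\sum_{j\in\mathbb Z}\Big[-(X^{(j+2)}-X^{(j)})\cdot(X^{(j+2)}-X^{(j)})-4\Big]
\end{equation}
has nonnegative terms. We denote by $\Cc$ the class of curves for which $\xi$ is onto and (\ref{excess}) is finite. We shall see that the choice of $X^{(0)}$ is immaterial.

For a timelike curve the $j$th term is the double integral of $\cosh d(S(x),S(x'))-1$ over the corresponding arc, where $d$ is the hyperbolic distance. Thus $\Cc$ contains the timelike curves $X(x)$, $x\in\R$, with square integrable curvature. It contains the timelike polygonal lines with sides bounded below and square summable angles. It also contains every \emph{compactly bent} curve, by which we mean two timelike rays joined by an arbitrary compact causal arc.

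\section{SO(2,1) Spin Equation and Defocusing NLSE for Regular Curves}

The equations of motion are
\begin{equation}\label{motion}
X_t=X_x\wedge X_{xx},\qquad S_t=S\wedge S_{xx}.
\end{equation}
We recall their known relation [3--6] to the NLSE $iu_t+u_{xx}-2|u|^2u=0$. The NLSE is the compatibility condition of the AKNS system
\begin{equation}\label{akns}
\phi_x=(z\hat e+U)\phi,\qquad \phi_t=(2z^2\hat e+2zU+W)\phi,
\end{equation}
where
\[
U=\begin{pmatrix}0&u\\ \bar u&0\end{pmatrix},\qquad
W=i\begin{pmatrix}-|u|^2&u_x\\-\bar u_x&|u|^2\end{pmatrix}.
\]
Let $G(x,t)\in SU(1,1)$ solve (\ref{akns}) at $z=0$, and put $\hat S=G^{-1}\hat eG$. Then $\widehat{S\wedge S_x}=2G^{-1}UG$, and $\psi=G^{-1}\phi$ satisfies
\begin{equation}\label{lax}
\psi_x=z\hat S\psi,\qquad \psi_t=\big(2z^2\hat S+z\,\widehat{S\wedge S_x}\big)\psi .
\end{equation}
The compatibility of (\ref{lax}) is the spin equation, and integration of $dX=S\,dx+S\wedge S_x\,dt$ gives the curve.

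Conversely, a parallel frame along a smooth timelike curve gives $\hat S=G^{-1}\hat eG$ with $G_x=UG$. The function $u$ is unique up to a constant phase, and the curvature is $2|u|$. We call the curve \emph{regular} if $x$ ranges over $\R$ and $u$ is a Schwartz function. The NLSE has global solutions in the Schwartz class [21,22], so regular curves move by (\ref{motion}) for all time. We call this the \emph{classical motion}.

For $\im z\ge0$ let $\phi_-\sim(1,0)^Te^{-izx}$ as $x\to-\infty$ and $\phi_+\sim(0,1)^Te^{izx}$ as $x\to+\infty$ be the Jost solutions [22]. The matrix
\begin{equation}\label{classicalF}
F(x,t,z)=G^{-1}\big(e^{izx}\phi_-,\ e^{-izx}\phi_+\big)
\end{equation}
is analytic in the upper half-plane $\C_+$, is continuous in its closure, and tends to $G^{-1}$ as $z\to\infty$ there. Both equations (\ref{lax}) are solved by
\begin{equation}\label{Psi}
\Psi=(\psi_-,\psi_+)=F\exp\big((zx+2tz^2)\hat e\big).
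\end{equation}

\section{The Eigenvalue Problem on a Rough Curve}

We first list the function theory that we need [23,24]. Write $h^*(z)=\overline{h(\bar z)}$. Let $N^+$ be the Smirnov class of $\C_+$, that is, the quotients of bounded analytic functions by bounded outer functions. A function in $N^+$ with boundary values in $L^2$ or $L^\infty$ belongs to $H^2$ or $H^\infty$. A nonzero analytic function with nonnegative real part is outer. We shall also use two classical theorems.

\emph{Krein's theorem.} An entire function $h$ is of bounded type in both half-planes and of exponential type at most $x$ if and only if $e^{ixz}h$ and $e^{ixz}h^*$ belong to $N^+$.

\emph{Levinson's log log theorem} (a special case). A family of entire functions is locally bounded if on each disc it obeys a common estimate $\log|h(z)|\le C/|\im z|$.

\subsection*{Weyl functions}

Although $u$ has no meaning for a general causal curve, the first equation in (\ref{lax}) does. It reads
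\begin{equation}\label{ev}
\frac{d\psi}{dr}=z\hat X'(r)\psi .
\end{equation}
Its transfer matrix $T(r',r;z)$ is entire, belongs to $SU(1,1)$ for real $z$, and satisfies
\begin{equation}\label{Tzero}
T(r',r;z)=I+z\big(\hat X(r')-\hat X(r)\big)+O(z^2).
\end{equation}
Put $Q(\psi)=|\psi_2|^2-|\psi_1|^2$. Causality means that $\hat e^{-1}\hat X'\ge0$. Since $dQ/dr=-2\im z\;\psi^\dagger\hat e^{-1}\hat X'\psi$, the quantity $Q$ is nonincreasing along solutions when $z\in\C_+$. With
\[
A=\begin{pmatrix}i&i\\-1&1\end{pmatrix},\qquad
J=A\hat eA^{-1}=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
H=A\hat e^{-1}\hat X'A^{-1},
\]
equation (\ref{ev}) becomes the canonical system $(A\psi)'=zJH(A\psi)$. Here $H$ is real, $H\ge0$, $\mathrm{tr}\,H=2$ and $\sqrt{\det H}=\xi'$. Also $\det\int H$ is the squared length of the chord. We quote four results on such systems in our notation. For (i), (ii) and (iii) see [23,25,26].

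(i) For $z\in\C_+$, the vectors $\psi$ with $Q(T(r',r)\psi)\ge0$ for all $r'\ge r$ form a line, spanned by $(s_+,1)^T$. Those with $Q(T(r',r)\psi)\le0$ for all $r'\le r$ form a line, spanned by $(1,s_-)^T$. The functions $s_\pm(r,z)$ are analytic in $z$, $|s_\pm|\le1$, and $m_\pm=i(1+s_\pm)/(1-s_\pm)$ are the Weyl functions. They depend continuously on $r$ and $\gamma$, for locally uniform convergence. By the uniqueness theorem of de Branges they determine $p(r+\cdot)$.

(ii) The entries of $T(r',r)$ are of bounded type in both half-planes, and $T(r',r)$ has exponential type $|\xi(r')-\xi(r)|$. This is the Krein--de Branges formula.

(iii) Let $\mu_\pm$ be the measures in the Herglotz representations of $m_\pm$. Suppose that no straight null segment starts at $r$, and that $r'>r$ is not interior to one. Then the de Branges space $\mathcal B(r,r')$ of the arc is contained isometrically in $L^2(\mu_+)$. Its elements are of bounded type and have no common real zero, and some of them have exponential type $\xi(r')-\xi(r)$. Its reproducing kernel tends to zero as $r'\to r$. The same holds to the left of $r$ with $\mu_-$.

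(iv) The curve belongs to $\Cc$, with $X^{(0)}=X(r)$, if and only if
\begin{equation}\label{szego}
\int_\R\frac{\log(1-|s_\pm(r,\lambda)|^2)}{1+\lambda^2}\,d\lambda>-\infty .
\end{equation}
This is the main theorem of [14], applied to both halves of the curve. To compare the statements, note that $\im m_\pm=(1-|s_\pm|^2)/|1-s_\pm|^2$ and that $1-s_\pm$ is outer.

On the real axis $T$ preserves $Q$. A change of $r$ therefore multiplies $1-|s_\pm|^2$ by the squared modulus of a nonzero function of bounded type. So (\ref{szego}) does not depend on $r$.

\subsection*{The Jost matrix}

Given a pair $s_\pm$ satisfying (\ref{szego}), let $g_\pm$ be outer with $|g_\pm|^2=(1-|s_\pm|^2)^{-1}$ on $\R$. We define the \emph{Jost matrix} and its determinant by
\begin{equation}\label{F}
F=(f_-,f_+)=\begin{pmatrix}g_-&g_+s_+\\ g_-s_-&g_+\end{pmatrix},\qquad
a=\det F=g_+g_-(1-s_+s_-).
\end{equation}
Each column is defined up to a constant of modulus one. Identities and limits of Jost matrices are always understood with a suitable choice of these constants.

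On $\R$ we have $Q(f_\pm)=\pm1$ and $|a|\ge1$. The function $a$ is outer, so the entries of $F$ and $F^{-1}$ lie in $N^+$. Throughout $\C_+$,
\begin{equation}\label{bounds}
|a|\ge1,\qquad |s_\pm|^2+|g_\pm|^{-2}\le1,\qquad
0\le\log|g_\pm(z)|\le\frac{1+|z|^2}{\im z}\log|g_\pm(i)|.
\end{equation}
The second inequality is the maximum principle, and it says that $|Q(f_\pm)|\ge1$. The third is Harnack's inequality.

If $R\in SU(1,1)$ is constant, then $RF$ is again of the form (\ref{F}). Indeed, $R$ preserves $Q$ and multiplies $g_\pm$ by functions that are bounded above and below. For a regular curve, (\ref{F}) agrees with (\ref{classicalF}). The columns of (\ref{classicalF}) span the lines in (i) and have $Q=\mp1$ on $\R$. Its diagonal entries are continuous and nonzero in $\overline{\C_+}\cup\{\infty\}$, hence outer.

Now we move the base point. Let $r'>r$, $x=\xi(r')-\xi(r)$ and $T=T(r',r)$. By (i), $Tf_\pm(r)=\alpha_\pm f_\pm(r')$ with scalar functions $\alpha_\pm$, and $|\alpha_\pm|=1$ on $\R$. By (ii) and Krein's theorem, $e^{ixz}\alpha_\pm$ and $e^{ixz}/\alpha_\pm$ belong to $N^+$. They are therefore inner functions with product $e^{2ixz}$. Hence $\alpha_\pm=e^{i\beta_\pm z}$ up to constants, with $|\beta_\pm|\le x$.

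Since $\alpha_+\alpha_-=a(r)/a(r')$ is outer, $\beta_-=-\beta_+$. The formula $T=F(r')\,\mathrm{diag}(\alpha_-,\alpha_+)F(r)^{-1}$ shows that $T$ has type at most $|\beta_+|$, so $|\beta_+|=x$. Finally, the monotonicity of $Q$ and (\ref{bounds}) give
\[
e^{-2\beta_+y}\le Q(Tf_+(r,iy))\le|g_+(r,iy)|^2=e^{o(y)}\qquad(y\to\infty),
\]
so $\beta_+\ge0$. We have obtained
\begin{equation}\label{transport}
T(r',r;z)F(r,z)=F(r',z)\exp\big(z(\xi(r')-\xi(r))\hat e\big).
\end{equation}
In particular $|a|$ does not depend on $r$. We call $\K(\Gamma)=\log|a(i)|$ the \emph{entropy} of the curve. It is a whole-line form of the entropy of [14,15].

\subsection*{Convergence and approximation}

We make $\Cc$ a metrizable space by declaring that
\begin{equation}\label{top}
\Gamma_n\to\Gamma\quad\text{if}\quad \gamma_n\to\gamma,\ \ \xi_n\to\xi\ \text{ locally uniformly, and }\ \K(\Gamma_n)\to\K(\Gamma).
\end{equation}
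Consider curves $\Gamma_n\in\Cc$ with $\gamma_n\to\gamma$ locally uniformly, and base points $r_n\to r$. Then $s_{\pm,n}\to s_\pm$ by (i). If $g_{\pm,n}(i)$ is bounded, then by (\ref{bounds}) a subsequence of $g_{\pm,n}$ converges locally uniformly to some $g_\pm^\infty$, and $|s_\pm|^2+|g_\pm^\infty|^{-2}\le1$. Since $1/g_\pm^\infty$ is a nonzero bounded function, $s_\pm$ satisfies (\ref{szego}). Moreover $|1/g_\pm^\infty|\le|1/g_\pm|$ on $\R$, and $1/g_\pm$ is outer. Hence
\begin{equation}\label{lsc}
\text{the limit curve belongs to }\Cc,\quad\text{and}\quad |g_\pm|\le|g_\pm^\infty|\ \text{ in }\C_+ .
\end{equation}

If the limit curve is already known to be in $\Cc$, then $1-s_{+,n}(i)s_{-,n}(i)$ has a nonzero limit. A bound on $\K(\Gamma_n)$ then bounds $g_{\pm,n}(i)$. So (\ref{lsc}) and the maximum principle for $g_\pm/g_\pm^\infty$ give
\begin{equation}\label{conv}
\K(\Gamma)\le\liminf\K(\Gamma_n),\qquad
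\K(\Gamma_n)\to\K(\Gamma)\iff F_n(r_n,\cdot)\to F(r,\cdot),
\end{equation}
the last convergence being locally uniform in $\C_+$. When it holds, (\ref{transport}) at $z=i$ shows that $\xi_n(r')-\xi_n(r_n)\to\xi(r')-\xi(r)$ for every $r'$. Thus in (\ref{top}) it suffices to check that $\xi_n(r_n)\to\xi(r)$.

Next we approximate a given $\Gamma\in\Cc$, starting with the Bernstein--Szeg\H o approximation used in [14]. A timelike ray has constant $s_\pm$, which can take any value in the unit disc, and for it $|Q(f_\pm)|=1$. Let $\Gamma^L$ agree with $\Gamma$ on $[-L,L]$ and continue as the rays with the values $s_\pm(\pm L,i)$. By (\ref{transport}), its Jost vectors at $r=0$, $z=i$ are those of $\Gamma$ divided by $|Q(f_\pm(\pm L,i))|^{1/2}\ge1$. Hence $\K(\Gamma^L)\le\K(\Gamma)$, and (\ref{conv}) gives $\Gamma^L\to\Gamma$ as $L\to\infty$.

Finally let $\Gamma$ be compactly bent, and straight outside $[-L,L]$. Keep $\gamma(0)$ and $\xi(0)$, and choose
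\begin{equation}\label{smooth}
p_n\in C^\infty,\qquad |p_n|<1,\qquad p_n=p\ \text{ for }|r|\ge L+1,\qquad p_n\to p\ \text{ a.e.}
\end{equation}
The resulting curves are regular. Their transfer matrices and arc lengths converge, while $f_\pm(\pm(L+1),z)$ are unchanged. By (\ref{transport}), $F_n\to F$. We conclude that \emph{the regular curves are dense in $\Cc$.}

\section{Time Evolution of the Eigenfunctions and Uniqueness}

We now state the law of motion without using derivatives of the curve. Let $\Gamma,\tilde\Gamma\in\Cc$. Choose points $X\in\Gamma$ and $\tilde X\in\tilde\Gamma$, with arc lengths $x,\tilde x$ and Jost matrices $F,\tilde F$. We say that $\tilde\Gamma$ is a \emph{$t$-evolute} of $\Gamma$ if
\begin{equation}\label{V}
V(z)=\tilde F(z)\exp\big((z(\tilde x-x)+2tz^2)\hat e\big)F(z)^{-1}
\end{equation}
extends from $\C_+$ to an entire function with
\begin{equation}\label{Vnorm}
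V(\lambda)\in SU(1,1)\ \ (\lambda\in\R),\qquad V(z)=I+z\,\widehat{(\tilde X-X)}+O(z^2).
\end{equation}
The last condition is a form of Sym's formula [27].

By (\ref{Tzero}) and (\ref{transport}), the definition does not depend on the chosen points. By (\ref{Psi}), the classical motion produces $t$-evolutes, with $V$ the fundamental matrix of (\ref{lax}). Multiplying the matrices $V$ adds the times, and inverting $V$ changes the sign of $t$. Taking determinants in (\ref{V}) gives
\begin{equation}\label{cons}
|\tilde a|=|a|\quad\text{in }\C_+ .
\end{equation}

To prove that a $t$-evolute is unique, it thus suffices to show that a $0$-evolute $\tilde\Gamma$ of $\Gamma$ equals $\Gamma$. For all but countably many $x$, the equation $\xi(r)=x$ has only one solution. Fix such $x$ and $r$, and take $\tilde x=x$. Let $Z$ be the space of entire functions $h$ with $h,h^*\in N^+$. By Krein's theorem they have zero exponential type. The entries of $V=\tilde FF^{-1}$ lie in $N^+$, and by (\ref{Vnorm}) the operation $*$ permutes them. So they lie in $Z$.

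\subsection*{Functions of zero type}

We first show that
\begin{equation}\label{germ}
Z\cap L^2(\mu_+)=Z\cap L^2(\mu_-)=\{0\}.
\end{equation}
The two cases are alike. Suppose that $\mathcal B_0=Z\cap L^2(\mu_+)$ is not zero. The absolutely continuous part of $\mu_+$ has density $\pi^{-1}|g_+(1-s_+)|^{-2}$. For $h\in\mathcal B_0$, the quotients of $h$ and $h^*$ by $g_+(1-s_+)$ therefore lie in $H^2$, with norms at most $\sqrt\pi\|h\|$. Hence
\[
|h(z)|+|h(\bar z)|\le C\|h\|\,|g_+(z)|\,(\im z)^{-1/2},\qquad z\in\C_+ .
\]
By (\ref{bounds}) and Levinson's theorem, the unit ball of $\mathcal B_0$ is locally bounded in $\C$. Since $H^2$ is complete, it follows that $\mathcal B_0$ is a Hilbert space with continuous point evaluations.

This space is invariant under $*$, and it contains $h(z)/(z-\zeta)$ whenever it contains $h$ and $h(\zeta)=0$. So it is a de Branges space [23, Theorem 23] whose elements have no common zero.

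We apply the ordering theorem [23, Theorem 35]. If two de Branges spaces consist of functions of bounded type, have no common real zeros, and are contained isometrically in the same $L^2(\mu)$, then one contains the other. By our choice of $r$, (iii) applies for some $r'>r$ arbitrarily close to $r$, and $\mathcal B(r,r')$ contains functions of positive type. Therefore $\mathcal B_0\subset\mathcal B(r,r')$. As $r'\to r$ the reproducing kernels tend to zero, so $\mathcal B_0=\{0\}$. This contradiction proves (\ref{germ}).

\subsection*{Rigidity}

Put $E=AVA^{-1}$. This matrix is real on $\R$ and has entries in $Z$. Also $\det E=1$ and $E(0)=I$. Extend $m_\pm$ to the lower half-plane by $m_\pm^*=m_\pm$, and define
\[
\nu_\pm=\begin{pmatrix}\pm m_\pm\\1\end{pmatrix},\qquad w_\pm=(1,\ \mp m_\pm),\qquad
M=-\frac{\nu_+\nu_-^T+\nu_-\nu_+^T}{2\det(\nu_+,\nu_-)} .
\]
Here $M$ is the usual whole-line Weyl matrix. From $w_\pm M=\pm\frac12\nu_\pm^T$ we get
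\begin{equation}\label{kernel}
w_\pm(z)[M(z)-M(\zeta)]w_\pm(\zeta)^T=m_\pm(z)-m_\pm(\zeta),
\end{equation}
and the mixed expression with $w_+(z)$ and $w_-(\zeta)$ vanishes. Thus $M$ is a matrix Herglotz function. Let $\rho$ be its measure.

The vector $Af_\pm$ is proportional to $\nu_\pm$, so $E\nu_\pm$ is proportional to $\tilde\nu_\pm$. Therefore $\tilde M=EME^T$, and Stieltjes inversion gives $d\tilde\rho=E\,d\rho\,E^T$. Both $\rho$ and $\tilde\rho$ integrate $(1+\lambda^2)^{-1}$. Hence each column $h=(h_1,h_2)^T$ of the entire matrix $(E^T-I)/z$ lies in $L^2(\rho)$. For such a column put
\[
Y(z)=\int\frac{d\rho(\lambda)h(\lambda)}{\lambda-z},\qquad k=Y-Mh .
\]
Inserting the Herglotz representation of $M$ replaces the Cauchy kernel by the difference quotient $(h(\lambda)-h(z))/(\lambda-z)$, so $k$ is entire. The entries of $Y$ and $M$ are linear combinations of Herglotz functions, so they lie in $N^+$. Since $k^*=k$, both components of $k$ lie in $Z$.

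For a scalar or matrix Herglotz function $m$, let $\mathcal L(m)$ be the Hilbert space of functions on $\C\setminus\R$ with reproducing kernel $(m(z)-m(\bar\zeta))/(z-\bar\zeta)$. By the Herglotz representation it consists of the Cauchy transforms of square integrable densities, to which constants are added if $m$ has a linear term. In particular $Y\in\mathcal L(M)$. The kernel identity (\ref{kernel}) says that multiplication by $w_\pm$ maps $\mathcal L(M)$ onto $\mathcal L(m_\pm)$. Hence
\[
w_\pm Y=m_\pm\big(\tfrac12h_1\mp k_2\big)+\big(k_1\pm\tfrac12h_2\big)
=\text{const}+\int\frac{q_\pm(\lambda)\,d\mu_\pm(\lambda)}{\lambda-z}
\]
on $\C\setminus\R$, with $q_\pm\in L^2(\mu_\pm)$.

Comparing the jumps across $\R$ we find $q_\pm=\frac12h_1\mp k_2$ almost everywhere with respect to $\mu_\pm$. By (\ref{germ}) both entire functions $\frac12h_1\mp k_2$ vanish. So $h_1=0$ for each column, that is, $E_{11}=1$ and $E_{21}=0$. Rotating both curves through the angle $\pi$ about $e$ replaces $E$ by $JEJ^{-1}$, and the same argument gives $E_{22}=1$ and $E_{12}=0$.

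Thus $V=I$. By (\ref{Vnorm}) the two base points coincide, and by (\ref{V}) so do the Weyl functions. By (i) the graphs are the same, and their arc length functions agree at the base point. We conclude that \emph{a curve in $\Cc$ has at most one $t$-evolute.}

\section{Existence and Continuity of the Motion}

Let $\Gamma_n\to\Gamma$ in $\Cc$, and suppose that $\tilde\Gamma_n$ is a $t_n$-evolute of $\Gamma_n$, with $t_n$ bounded. On $\Gamma_n$ take the base point $r=0$, with arc length $x_n=\xi_n(0)$. On $\tilde\Gamma_n$ take base points $\tilde X_n$ with bounded arc lengths $\tilde x_n$. By (\ref{conv}), $F_n\to F$.

At first we know nothing about the position or direction of $\tilde\Gamma_n$. Choose $R_n\in SU(1,1)$ so that the Jost matrix $R_n\tilde F_n$ has $s_+(i)=0$. For this matrix, (\ref{F}) and (\ref{cons}) give $|g_+(i)g_-(i)|=|a_n(i)|$, which is bounded. Both factors are at least one, so each is bounded. We apply (\ref{bounds}) to $R_n\tilde F_n$ and to $F_n$ in (\ref{V}), and obtain
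\begin{equation}\label{apriori}
\log\|R_nV_n(z)\|\le C(1+|z|^2)\Big(1+\frac1{|\im z|}\Big)
\end{equation}
in $\C_+$. The same estimate holds in the lower half-plane, since $*$ permutes the entries of $R_nV_n$.

By Levinson's theorem, $R_nV_n$ is locally bounded in $\C$. At $z=0$ this says that $R_n$, and hence $R_n^{-1}$, is bounded. Therefore
\begin{equation}\label{normal}
V_n\ \text{ is locally bounded in }\C,\ \text{ uniformly for bounded } t_n \text{ and } \tilde x_n .
\end{equation}
In particular $\tilde X_n$ is bounded, by (\ref{Vnorm}).

Now let $t_n\to t$ and take $\tilde x_n=x_n$. Along a subsequence $V_n\to V$ and $\tilde X_n\to\tilde X$, and the 1-Lipschitz functions $\tilde\gamma_n$ converge locally uniformly. Let $\tilde\Gamma$ be the limit curve, with arc length $\xi(0)$ at $\tilde X$. The matrix $V$ satisfies (\ref{Vnorm}), and
\[
\tilde F_n\to F^\infty=VF\exp(-2tz^2\hat e)\qquad\text{locally uniformly in }\C_+ .
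\]
By (\ref{lsc}), $\tilde\Gamma\in\Cc$, and its Jost matrix is $\tilde F=F^\infty\mathrm{diag}(\eta_-,\eta_+)$ with analytic $\eta_\pm$, $|\eta_\pm|\le1$.

It remains to show that no entropy has been lost in the limit. Since $V$ is entire and lies in $SU(1,1)$ on $\R$, the columns of $F^\infty$ have boundary values with $|Q|=1$. So $\eta_\pm$ are inner. Their product $\tilde a/a$ is outer, and hence both are constants of modulus one. Thus $F^\infty$ is itself the Jost matrix of $\tilde\Gamma$, and $\tilde\Gamma$ is a $t$-evolute of $\Gamma$. By (\ref{conv}) and the remark after it, $\tilde\Gamma_n\to\tilde\Gamma$ in $\Cc$. By Section 5 the limit does not depend on the subsequence, so the whole sequence converges.

Taking regular $\Gamma_n$ with their classical motion, we see that every $\Gamma\in\Cc$ has a $t$-evolute, which we call $\Phi_t\Gamma$. Taking arbitrary $\Gamma_n$, we see that it depends continuously on $(t,\Gamma)$. The group law follows from uniqueness. Since regular curves are dense, we have proved our main result.

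\begin{theorem}
The classical motion (\ref{motion}) has a unique continuous extension $\Phi:\R\times\Cc\to\Cc$. The maps $\Phi_t$ form a group of homeomorphisms. They conserve $|a(z)|$ for all $z\in\C_+$, and in particular the entropy. The curve $\Phi_t\Gamma$ is the only curve in $\Cc$ related to $\Gamma$ by (\ref{V}) and (\ref{Vnorm}).
\end{theorem}

\section{Spin Fields of Finite Magnetization}

On an important subclass the topology can be described without spectral theory. Define the \emph{magnetization}
\begin{equation}
\M(\Gamma)=\int_\R\big(1-\sqrt{1-|p|^2}\big)\,dr,\qquad \tfrac12\|p\|_2^2\le\M\le\|p\|_2^2 .
\end{equation}
For a timelike curve $\M=\int(S_1-1)\,dx$. Since $S_1-1\le\frac12(S_2^2+S_3^2)$, it is finite whenever $S-e\in L^2(\R)$. Let $\Cc_0$ be the set of causal curves with $p\in L^2$, with the complete metric
\begin{equation}\label{metric}
|\gamma(0)-\tilde\gamma(0)|+|\xi(0)-\tilde\xi(0)|+\|p-\tilde p\|_{2}.
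\end{equation}
Let $\M_+(r)$ and $\M_-(r)$ be the parts of $\M$ to the right and to the left of $r$.

First suppose that $p$ vanishes outside $[-L,L]$, with $L>r$. By (\ref{transport}),
\[
f_+(r,z)=e^{iz(\xi(L)-\xi(r))}\,T(L,r;z)^{-1}(0,1)^T .
\]
Then (\ref{Tzero}) gives $g_+(r,iy)=1+y\M_+(r)+O(y^2)$. On the other hand
\[
\frac{\log|g_+(r,iy)|}{y}=\frac1\pi\int\frac{\log|g_+(r,\lambda)|}{\lambda^2+y^2}\,d\lambda
\]
is nonincreasing in $y$. Comparing $y=1$ with $y\to0$, and arguing likewise on the left, we obtain
\begin{equation}\label{tail}
\log|g_\pm(r,i)|\le\M_\pm(r).
\end{equation}
For general $p\in L^2$ we truncate $p$ and use (\ref{lsc}). This shows that $\Cc_0\subset\Cc$ and that (\ref{tail}) holds on $\Cc_0$.

Next let $\Gamma_n\to\Gamma$ in the metric (\ref{metric}). Then $\gamma_n$ and $\xi_n$ converge locally uniformly. By (i) and (\ref{transport}), the ratio $|g_{+,n}(0,i)/g_{+,n}(L,i)|$ converges to the corresponding ratio for $\Gamma$. So (\ref{tail}) gives
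\[
\limsup_n\log|g_{+,n}(0,i)|\le\log|g_+(0,i)|+\sup_n\M_{+,n}(L).
\]
The last term tends to zero as $L\to\infty$, and the same holds for $g_-$. Hence $\limsup\K(\Gamma_n)\le\K(\Gamma)$, and by (\ref{conv}) we have $\Gamma_n\to\Gamma$ in $\Cc$.

Regular curves with compactly supported $p$ are dense in $\Cc_0$. Their classical motion conserves $\M$, because $S_t=(S\wedge S_x)_x$ and $\widehat{S\wedge S_x}=2G^{-1}UG$ decreases rapidly in $x$. The functionals $\M$ and $\M-\frac12\|p\|_2^2$ are convex and norm continuous on $\{p\in L^2:|p|\le1\}$, and so they are weakly lower semicontinuous. Approximation and Theorem 1 therefore give $\M(\Phi_t\Gamma)\le\M(\Gamma)$ on $\Cc_0$. Applying this to $\Phi_{-t}$ gives equality.

Finally let $\Gamma_n\to\Gamma$ in $\Cc_0$ and $t_n\to t$. The slopes $\tilde p_n$ of $\Phi_{t_n}\Gamma_n$ are bounded in $L^2$, so by Theorem 1 they converge weakly to the slope $\tilde p$ of $\Phi_t\Gamma$. The magnetizations converge too. The lower semicontinuity of $\M-\frac12\|p\|_2^2$ then gives $\limsup\|\tilde p_n\|_2\le\|\tilde p\|_2$, and the convergence is strong. We have proved the following.

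\begin{theorem}
The class $\Cc_0$ is contained in $\Cc$ and is invariant under $\Phi_t$. The magnetization is conserved, and $\Phi:\R\times\Cc_0\to\Cc_0$ is continuous in the metric (\ref{metric}).
\end{theorem}

The scaling $S(x,t)\mapsto S(\lambda x,\lambda^2t)$ leaves $\dot H^{1/2}$ invariant. Theorem 2 applies to all data with $S-e\in H^\sigma$, for every $\sigma\ge0$.

\section{Smoothing of Corners and Formation of Null Segments}

Let $\Gamma$ be compactly bent, and let $X_n(x,t)$ be the classical motions of the regular curves (\ref{smooth}). We shall bound all derivatives of $X_n$ for $t>0$. We use a trace formula of the kind introduced by Deift and Trubowitz [28], with the contour turned in the manner of Deift and Zhou [29]. The index $n$ is omitted for the moment.

At $t=0$ the function $u$ has compact support, so the solutions $\psi_\pm$ of (\ref{Psi}) are entire in $z$. By (\ref{lax}) this remains true for all $t$. Let $\sigma_1$ be the matrix that exchanges the two components. Put $\psi^\#(z)=\sigma_1\overline{\psi(\bar z)}$ for vectors and $P^\#(z)=\sigma_1\overline{P(\bar z)}\sigma_1$ for matrices. The matrices $\Psi_+=(\psi_+^\#,\psi_+)$ and $\Psi_-=(\psi_-,\psi_-^\#)$ solve (\ref{lax}) and have determinant one. Hence
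\begin{equation}\label{scatter}
\psi_-=a\psi_+^\#+b_+\psi_+,\qquad \psi_+=a\psi_-^\#+b_-\psi_-,
\end{equation}
where $b_+=\det(\psi_+^\#,\psi_-)$ and $b_-=\det(\psi_+,\psi_-^\#)$ do not depend on $x$ and $t$.

We evaluate $b_\pm$ at $t=0$ and $x_\pm=\xi(\pm(L+1))$. There $f_\pm$ is independent of $z$, and $F\to G^{-1}$ as $z\to\infty$. The transfer matrix between the two points has norm at most $e^{C|z|}$. It follows that
\begin{equation}\label{b}
|b_\pm(z)|\le Ce^{C|z|},\qquad b_\pm(z)e^{\pm2izx_\pm}\to0\quad(z\to\infty,\ \im z\ge0).
\end{equation}
The first statement is uniform in $n$, and the second holds for each $n$.

Put $P=\Psi\hat e\Psi^{-1}$ and $P_\pm=\Psi_\pm\hat e\Psi_\pm^{-1}$. The matrices $P_\pm=P_\pm^\#$ are entire. The matrix $P=F\hat eF^{-1}$ is analytic in $\C_+$, continuous in its closure, and tends to $\hat S$ at infinity. Writing $\psi^\perp=(\psi_2,-\psi_1)$, we find from (\ref{scatter}) that
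\begin{equation}\label{jump}
P-P_\pm=-2i\,\frac{b_\pm}{a}\,\psi_\pm\psi_\pm^\perp
=-2i\,\frac{b_\pm}{a}\,e^{\pm(2izx+4itz^2)}f_\pm f_\pm^\perp .
\end{equation}

Let $\Lambda$ be the union of the four rays $\arg z=\pm\pi/4,\pm3\pi/4$. Define $\Pi$ to be $P_+$, $P$, $P_-$ and $P^\#$ in the right, upper, left and lower sectors. For $t>0$, (\ref{b}) shows that (\ref{jump}) tends to zero at infinity, in $0\le\arg z\le\pi/4$ for the upper sign and in $3\pi/4\le\arg z\le\pi$ for the lower sign. Since $\Pi^\#=\Pi$, we have $\Pi\to\hat S$ uniformly at infinity. Cauchy's formula at $z=i$ gives
\begin{equation}\label{trace}
\hat S(x,t)=P(x,t,i)-\frac1{2\pi i}\int_\Lambda\frac{\Delta(x,t,\zeta)}{\zeta-i}\,d\zeta .
\end{equation}
Here $\Delta$ is the jump of $\Pi$. Up to sign it is (\ref{jump}) on the upper rays, and its image under $\#$ on the lower rays.

Now let $(x,t)$ range over a compact subset of $\R\times(0,\infty)$. By (\ref{normal}), $\Psi$ is bounded for $|z|\le1$, uniformly in $n$. Since $|a|\ge1$, this bounds $P(x,t,i)$, and it bounds $\Delta$ for $|\zeta|\le1$. It also bounds $g_\pm(i)$, so (\ref{bounds}) gives $|f_\pm|\le Ce^{C|\zeta|}$ on the upper rays for $|\zeta|\ge1$. With (\ref{b}) and (\ref{jump}) we obtain
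\begin{equation}\label{gauss}
\|\Delta(x,t,\zeta)\|\le C\exp\big(C|\zeta|-4t|\zeta|^2\big),\qquad\zeta\in\Lambda,
\end{equation}
with $C$ independent of $n$. So (\ref{trace}) bounds $S_n$.

By (\ref{lax}) we have $\partial_x\Delta=\zeta[\hat S,\Delta]$ and $\partial_xP(i)=i[\hat S,P(i)]$. Differentiating (\ref{trace}) $j$ times therefore bounds $\partial_x^jS_n$ in terms of lower derivatives and moments of (\ref{gauss}). By induction all $x$-derivatives are bounded. Equation (\ref{motion}) then bounds the $t$-derivatives, and (\ref{normal}) bounds $X_n$ itself.

Hence a subsequence of $X_n$ converges in $C^\infty_{\rm loc}(\R\times(0,\infty))$ to a solution $X$ of (\ref{motion}) with $X_x\cdot X_x=-1$. By Theorem 1, $X(x,t)$ is a point of $\Phi_t\Gamma$ with arc length $x$. Its first component has $x$-derivative at least one, so $X(\cdot,t)$ traces the whole of $\Phi_t\Gamma$. For $t<0$ we use $P_-$ in the right sector and $P_+$ in the left sector, and the argument is the same. We have proved the following.

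\begin{theorem}
Let $\Gamma$ consist of two timelike rays joined by any compact causal arc. Then $\Phi_t\Gamma$ is smooth and timelike for every $t\ne0$. Its arc length parametrization is a $C^\infty$ solution of (\ref{motion}) on $\R\times(\R\setminus\{0\})$.
\end{theorem}

This covers every timelike polygonal line with finitely many corners, whatever their positions and angles. By Theorem 1, all ways of rounding the corners as in (\ref{smooth}) lead to the same limiting motion.

As a last application, take $p=(1,0)$ on $[0,\ell]$, $p=0$ elsewhere, and $\xi(0)=0$. This is a straight line interrupted by a null segment. By Theorems 2 and 3, the spin field $S(x,t)$ of $\Phi_t\Gamma$ is a smooth solution of the spin equation for $t<0$, with $\int(S_1-1)\,dx=\ell$. Let $\xi_t$ be the arc length function of $\Phi_t\Gamma$. For continuous $\chi$ of compact support, Theorem 1 gives, as $t\to0$,
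\[
\int\chi(x)S_1(x,t)\,dx=\int\chi(\xi_t(r))\,dr\longrightarrow\int\chi(\xi(r))\,dr=\int\chi\,dx+\ell\chi(0).
\]
In other words,
\begin{equation}
(S_1(x,t)-1)\,dx\rightharpoonup\ell\,\delta_0\qquad(t\to0).
\end{equation}
Thus a smooth solution of the SO(2,1) spin equation can concentrate all its magnetization at one point in finite time. The curve passes continuously through this singularity, as a curve with a null segment, and is smooth again afterwards.

\section{Conclusions}

We have shown that the motion of curves associated with the SO(2,1) spin equation is globally well-posed on the causal curves of finite chord-arc excess, and on those of finite magnetization. This does not conflict with the ill-posedness of the NLSE below $H^{-1/2}$, because we follow the curve and never form the field $u$ of a rough curve. As in [8], a general solution is the unique limit of classical solutions. It is also characterized by the linear evolution (\ref{V}), (\ref{Vnorm}) of its eigenfunctions. We have proved that it satisfies (\ref{motion}) pointwise for $t\neq0$ when the initial curve is compactly bent, but we do not claim this for general data.

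The argument uses the positivity supplied by the causal character of the curve, together with the Szeg\H o condition. It therefore does not cover Euclidean curves, spacelike curves or periodic polygons.

\section*{References}
\begin{enumerate}
\item H. Hasimoto, A soliton on a vortex filament, J. Fluid Mech. \textbf{51}, (1972) 477-485.
\item M. Lakshmanan, Continuum spin system as an exactly solvable dynamical system, Phys. Lett. A \textbf{61}, (1977) 53-54.
\item V. E. Zakharov and L. A. Takhtajan, Equivalence of the nonlinear Schr\"odinger equation and the equation of a Heisenberg ferromagnet, Theor. Math. Phys. \textbf{38}, (1979) 17.
\item Q. Ding, A note on the NLS and the Schr\"odinger flow of maps, Phys. Lett. A \textbf{248}, (1998) 49-56.
\item Q. Ding and J. Inoguchi, Schr\"odinger flows, binormal motion for curves and the second AKNS-hierarchies, Chaos Solitons Fractals \textbf{21}, (2004) 669-677.
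\item G. Muniraja and M. Lakshmanan, Motion of space curves in three-dimensional Minkowski space $R_1^3$, SO(2,1) spin equation and defocusing nonlinear Schr\"odinger equation, arXiv preprint (April 2010).
\item A. Nahmod, J. Shatah, L. Vega and C. Zeng, Schr\"odinger maps and their associated frame systems, arXiv:math/0612481.
\item B. Harrop-Griffiths, R. Killip and M. Visan, Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$, Forum Math. Pi \textbf{12}, (2024) e6.
\item V. Banica and L. Vega, Turbulent solutions of the binormal flow and the 1D cubic Schr\"odinger equation, arXiv:2412.14013.
\item S. Kotani, Y. Wang, J. Xu and S. Zhang, Global flows for the cubic nonlinear Schr\"odinger equation without decay assumptions, arXiv:2609.23324.
\item V. Banica and L. Vega, Evolution of polygonal lines by the binormal flow, Ann. PDE \textbf{6}, (2020), arXiv:1807.06948.
\item F. de la Hoz, Self-similar solutions for the 1-D Schr\"odinger map on the hyperbolic plane, Math. Z. \textbf{257}, (2007) 61-80.
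\item F. de la Hoz, S. Kumar and L. Vega, Vortex filament equation for a regular polygon in the hyperbolic plane, arXiv:2007.04944.
\item R. V. Bessonov and S. A. Denisov, De Branges canonical systems with finite logarithmic integral, Anal. PDE \textbf{14}, (2021), arXiv:1903.05622.
\item R. V. Bessonov and S. A. Denisov, Sobolev norms of $L^2$-solutions to NLS, arXiv:2211.07051.
\item C. Remling, Toda maps, cocycles, and canonical systems, arXiv:1712.00503.
\item C. Remling, Polynomial Toda maps are transfer matrices, arXiv:2503.02153.
\item I. Hur and D. C. Ong, Restrictions on the existence of a canonical system flow hierarchy, arXiv:1811.11366.
\item A. Volberg and P. Yuditskii, On the inverse scattering problem for Jacobi matrices with the spectrum on an interval, a finite system of intervals or a Cantor set of positive length, Commun. Math. Phys. \textbf{226}, (2002) 567-605.
\item T. Tao and C. Thiele, Nonlinear Fourier analysis, arXiv:1201.5129.
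\item M. Tsutsumi, Weighted Sobolev spaces and rapidly decreasing solutions of some nonlinear dispersive wave equations, J. Differential Equations \textbf{42}, (1981) 260-281.
\item L. D. Faddeev and L. A. Takhtajan, Hamiltonian Methods in the Theory of Solitons, Springer-Verlag, Berlin (1987).
\item L. de Branges, Hilbert Spaces of Entire Functions, Prentice-Hall, Englewood Cliffs (1968).
\item P. Koosis, The Logarithmic Integral I, Cambridge University Press, Cambridge (1988).
\item C. Remling, Spectral Theory of Canonical Systems, De Gruyter, Berlin (2018).
\item R. Romanov, Canonical systems and de Branges spaces, arXiv:1408.6022.
\item A. Sym, Soliton surfaces, Lett. Nuovo Cimento \textbf{33}, (1982) 394-400.
\item P. Deift and E. Trubowitz, Inverse scattering on the line, Commun. Pure Appl. Math. \textbf{32}, (1979) 121-251.
\item P. Deift and X. Zhou, A steepest descent method for oscillatory Riemann-Hilbert problems. Asymptotics for the MKdV equation, Ann. Math. \textbf{137}, (1993) 295-368.
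\end{enumerate}

\end{document}
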